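\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}[1]{\left\Vert#1\right\Vert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Logarithmic growth of the critical norm for radial, non-scattering solutions of energy subcritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study real, radial solutions of the focusing wave equation
\begin{equation}\label{w}
\left\{\begin{array}{l}
(\partial_t^2-\Delta)u=|u|^{p-1}u,\qquad (t,x)\in\R\times\R^3,\\[2pt]
(u,\partial_tu)\big|_{t=0}=(u_0,u_1)\in\HH=\dot H^{s}\times\dot H^{s-1},
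\end{array}\right.
\end{equation}
where $s=\frac32-\frac2{p-1}$ is the scale invariant exponent and
\[
1+\sqrt2<p<5 .
\]
These are all the energy subcritical powers above John's exponent \cite{J}. We write $\vec u=(u,\partial_tu)$, and $T_+$ for the final time of existence (Definition \ref{dsol}). The data need not have finite energy, nor any decay beyond membership in $\HH$.

Our main estimate (Theorem \ref{tmain}) is the following. There is $c_p>0$, depending only on $p$, such that if $T_+=+\infty$ and $u$ does not scatter, then
\begin{equation}\label{log}
\liminf_{t\to+\infty}\frac{\n{\vec u(t)}_{\HH}}{(\log t)^{1/2}}\geq c_p .
\end{equation}
The same proof shows that if $T_+<+\infty$, then
\begin{equation}\label{fin}
\lim_{t\uparrow T_+}\n{\vec u(t)}_{\HH}=+\infty .
\end{equation}
In particular, radial solutions which are bounded in $\HH$ are global and scatter also in the subconformal range $1+\sqrt2<p<3$.

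The exponent $1/2$ in \eqref{log} is optimal for $p=3$. Indeed, Duyckaerts and Negro \cite{DN} constructed global, radial, non-scattering solutions of the cubic equation with $\n{\vec u(t)}_{\HH}^2\approx\log t$. They conjectured that, for some $\beta>0$, a bound $\n{\vec u(t)}_\HH=O((\log t)^\beta)$ forces scattering \cite[Conjecture 4]{DN}. By \eqref{log}, this holds for radial solutions exactly when $\beta<1/2$. Estimate \eqref{log} is false for $p=5$, because of the stationary solution $(1+|x|^2/3)^{-1/2}$.

To prove \eqref{log}, we show that a non-scattering solution emits a fixed amount of radiation in \emph{every} late dyadic interval of time. Thus, at time $t$, each of about $\log t$ dyadic distances behind the light cone contributes to the norm. The main step is a ``rigidity theorem'' (Theorem \ref{trig}), which assumes no bound on the size of the solution: if the radiation is small at one scale, then the solution is small in the whole exterior of a light cone, up to its vertex. For $p<3$ this follows from a continuity argument in the radial variable. For $p\geq3$ a static tail $\ell/|x|$ carries no radiation and could hide a large core. We follow such a tail towards the origin. It cannot reach the non-linear regime if $p=3$, while for $3<p<5$ it is trapped near the singular stationary solution $\kappa|x|^{-2/(p-1)}$, which is impossible for a solution in $\HH$.

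The question whether a bound in $\HH$ implies scattering has been much studied. For radial solutions in $\R^3$ it was answered by Kenig--Merle \cite{KM} (defocusing, $p>5$), Duyckaerts--Kenig--Merle \cite{DKM} (focusing, $p>5$), Shen \cite{S1} ($3<p<5$) and Dodson--Lawrie \cite{DL} ($p=3$). These works show that the norm of a non-scattering solution is unbounded, and give no rate. Duyckaerts--Roy \cite{DR} proved that it tends to infinity when $p>5$. Duyckaerts--Yang \cite{DY} obtained this for $p>3$, $p\ne5$, in a different critical space, which is smaller than $\HH$ when $p<5$. They asked about $\HH$ itself, and about explicit lower bounds like the one of Merle--Rapha\"el \cite{MR} for blow-up in the Schr\"odinger equation. For $p<3$, the closest result we know is due to Killip--Stovall--Visan \cite{KSV}. It gives unboundedness of the norm in the case $T_+<+\infty$, for radial data in $H^1\times L^2$ and $p>5/2$. In the radial defocusing case with $3\le p<5$, Dodson \cite{D1,D2} has removed the a priori bound altogether.

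Several of our tools come from these papers. The integration of $(\partial_t\pm\partial_r)(ru)$ along characteristics out to infinity, for solutions which do not disperse, is from \cite{KM}. The identification of solutions without radiation with singular stationary solutions is the basis of the channel of energy method of \cite{DKM}; see \cite{S1,S2} for subcritical powers. Proposition \ref{pliou}(a) is a version of it. Obtaining a logarithm by adding up disjoint scales is the scheme of \cite{MR}. What is added here is Theorem \ref{trig}, which replaces the profile decomposition, and hence the need for an a priori bound.

Section 2 contains the local theory. In Section 3 we state the rigidity theorem and prove it away from the axis $r=0$. In Section 4 we deduce \eqref{log} and \eqref{fin} from it. Its proof is completed in Section 5 for $p<3$ and in Section 6 for $p\geq3$. We do not treat non-radial solutions, and we give no rate in \eqref{fin}.

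\section{The Cauchy Problem}

Constants depend only on $p$, unless otherwise indicated. Let $F(z)=|z|^{p-1}z$ and
\[
\alpha=s-\frac12=\frac{p-3}{p-1},\qquad
m=\begin{cases}p,&p<3,\\ 2p,&p\geq3,\end{cases}\qquad
\sigma=\alpha+\frac1m .
\]
Then $\alpha<\frac12$ and $0<\sigma<1$. For $p<3$, the inequality $\sigma>0$ is the condition $p>1+\sqrt2$. In the half plane $r=|x|>0$ we use
\[
\xi=t+r,\qquad\eta=t-r,\qquad d\mu=r^{-2}\,dr\,dt,\qquad w=ru,\qquad z=r^{-\alpha}w .
\]
Equation \eqref{w} becomes
\begin{equation}\label{1d}
\partial_t^2w-\partial_r^2w=N,\qquad N=r^{\alpha-2}h,\qquad h=F(z),
\end{equation}
and its scaling is $z\mapsto z(Lt,Lr)$, which preserves $\mu$. For a subset $D$ of the half plane, and for $I\subset\R$, we set
\[
\n z_D=\n z_{L^m(D,d\mu)},\qquad
[g]_I=\Big(\iint_{I\times I}\frac{|g(x)-g(x')|^m}{|x-x'|^{1+m\sigma}}\,dx\,dx'\Big)^{1/m}.
\]
Here $D$ is always intersected with the time interval under consideration. Note that $\n z_D^m=\iint_Dr^{-1-m\sigma}|w|^m\,dr\,dt$. The exterior of the light cone with vertex $(t,r)=(y,0)$ is
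\[
\Omega_y=\{r>|t-y|\}=\{\eta<y<\xi\}.
\]

A radial free wave with data in $\HH$ has the form $ru=g(\xi)-g(\eta)$. Its \emph{profile} $g\in\dot H^s(\R)$ is defined modulo constants, and by Plancherel's theorem $\n g_{\dot H^s}$ is a fixed multiple of $\n{\vec u}_\HH$. We write $z[g]=r^{-\alpha}(g(\xi)-g(\eta))$. The embeddings $\dot H^s\subset\dot B^\sigma_{m,2}\subset\dot B^\sigma_{m,m}$ give
\begin{equation}\label{free}
\n{z[g]}_{\{\xi,\eta\in I\}}\le C[g]_I\le C\n g_{\dot H^s}.
\end{equation}
This is a weighted Strichartz estimate of Hidano \cite{H}; see also \cite{FW}. For a solution of an inhomogeneous equation, $g_\tau$ denotes the profile of the free wave which has the same data at time $\tau$.

\begin{lem}\label{lstr}
Let $J$ be an interval, $t_0\in J$ and $h\in L^{m/p}(d\mu)$. Let $u$ be given by Duhamel's formula, with source $r^{\alpha-3}h$ and radial data in $\HH$ at $t_0$. Then $\vec u\in C(J;\HH)$ and
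\[
\sup_{t\in J}\n{g_t-g_{t_0}}_{\dot H^s}+\n{z-z[g_{t_0}]}_{\{t\in J\}}\le C\n h_{L^{m/p}(d\mu)} .
\]
\end{lem}

\begin{proof}
In terms of profiles, Duhamel's formula says that for $\varphi\in C_0^\infty(\R)$
\begin{equation}\label{duh}
\langle g_{t_2}'-g_{t_1}',\varphi\rangle=\frac12\iint_{t_1<t<t_2}\big(\varphi(\xi)-\varphi(\eta)\big)\,r^\alpha h\,d\mu .
\end{equation}
If $p<3$, then $m/p=1$, and $r^\alpha|\varphi(\xi)-\varphi(\eta)|\le C\n\varphi_{\dot H^{1-s}}$ by Morrey's inequality. If $p\geq3$, then $m/p=2$, and the $L^2(d\mu)$ norm of $r^\alpha(\varphi(\xi)-\varphi(\eta))$ is a multiple of $\n\varphi_{\dot H^{1-s}}$. This bounds the first term. By \eqref{free}, the Duhamel operator without its time truncation is then bounded from $L^{m/p}(d\mu)$ to $L^m(d\mu)$. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from $L_t^{q_1}$ to $L_t^{q_2}$ (with values in Banach spaces) remains bounded after truncation to $t'<t$, if $q_1<q_2$. This bounds the second term.
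\end{proof}

\begin{dfn}\label{dsol}
A radial function $u$ is a solution of \eqref{w} on an interval $J$ if $\vec u\in C(J;\HH)$, $\n z_{\{t\in J'\}}<\infty$ for all compact $J'\subset J$, and Duhamel's formula holds. It \emph{scatters} if it is defined for all large $t$ and $g_t$ converges in $\dot H^s$ as $t\to+\infty$; that is, $\vec u$ approaches a free wave in $\HH$.
\end{dfn}

By \eqref{free}, Lemma \ref{lstr} and the contraction principle in $L^m(d\mu)$, radial data in $\HH$ give a unique solution on a maximal interval $[0,T_+)$. Moreover, in the usual way,
\begin{equation}\label{crit}
\n z_{\{0<t<T_+\}}<\infty\quad\Longrightarrow\quad T_+=+\infty\text{ and $u$ scatters.}
\end{equation}

\begin{rem}
For $p\geq3$ these are the usual solutions \cite{LS}, for which $u\in L^{2(p-1)}_{t,x}$ and $D^{s-1/2}u\in L^4_{t,x}$ locally in time. The source has time exponent $4/3$ in that theory and $2$ in ours, so the Christ--Kiselev lemma shows that each class of solutions is contained in the other.
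\end{rem}

We will often use a \emph{continuity argument}: if a quantity $X$ starts from $0$, varies continuously, and satisfies $X\le a+CX^p$ with $a$ small in terms of $C$, then $X\le2a$.

\begin{lem}\label{lcaus}
There is $\delta_0>0$ such that every solution on an interval $[t_0,t_1]$ has the following properties.
\begin{itemize}
\item[i)] If $D=\{\eta<y\}$ and $\n{z[g_{t_0}]}_D\le\delta_0$, then $\n z_D\le2\n{z[g_{t_0}]}_D$.
\item[ii)] If $y<y'\le+\infty$, $[g_{t_0}]_{(y,y')}\le\delta_0$ and $\n z_{\Omega_y}\le\delta_0$, then $\n z_{\{y<\eta<\xi<y'\}}\le1$.
\item[iii)] If $y'<y$, $[g_{t_1}]_{(y',y)}\le\delta_0$ and $\n z_{\Omega_y}\le\delta_0$, then $\n z_{\{y'<\eta<\xi<y\}}\le1$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{duh}, a source at $(\xi',\eta')$ changes the profile by a multiple of $1_{(\eta',\xi')}$. It therefore affects a later point $(\xi,\eta)$ only if $\eta'<\eta<\xi'<\xi$. So in i) we may replace $h$ by $1_Dh$, and Lemma \ref{lstr} gives $\n z_D\le\n{z[g_{t_0}]}_D+C\n z_D^p$. For $D=\{y<\eta<\xi<y'\}$, only the sources in $D\cup\Omega_y$ matter, so that
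\[
\n z_D\le C[g_{t_0}]_{(y,y')}+C\n z_{\Omega_y}^p+C\n z_D^p .
\]
A continuity argument in the final time gives i) and ii). Part iii) is ii) with time reversed.
\end{proof}

We measure the size of a profile at the scale $L$ by the seminorm
\[
\omega_L(g)=L^{-\sigma}\inf_{c\in\R}\n{g-c}_{L^m(-2L,4L)}+[g]_{(2L,4L)} .
\]
It respects the scaling: $\omega_L(g)=\omega_1(L^{-\alpha}g(L\,\cdot))$.

\begin{lem}\label{lsum}
For $g\in\dot H^s(\R)$ and $\tau,\rho>0$ we have
\begin{equation}\label{sum}
\sum_{L\in2^{\mathbb Z}}\omega_L(g)^2\le C\n g_{\dot H^s}^2,
\end{equation}
\begin{equation}\label{short}
\n{z[g]}_{\{0<t<\tau,\ r>\rho\}}\le C(\tau/\rho)^{1/m}\n g_{\dot H^s}.
\end{equation}
\end{lem}

\begin{proof}
The Sobolev embedding on an interval gives
\[
[g]_{(2L,4L)}^2\le C\iint_{(2L,4L)^2}\frac{|g(x)-g(x')|^2}{|x-x'|^{1+2s}}\,dx\,dx',
\]
and these intervals are disjoint. Next, let $P_k$ be the Littlewood--Paley projections and $c_k=\n{P_kg}_{\dot H^s}$. By Bernstein's inequality, $\n{P_kg}_{L^m}\le C2^{-k\sigma}c_k$ and $\n{P_kg'}_{L^\infty}\le C2^{k(1-\alpha)}c_k$. Hence the first term of $\omega_L(g)$ is at most
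\[
C\sum_kc_k\min\big((2^kL)^{-\sigma},(2^kL)^{1-\alpha}\big),
\]
and \eqref{sum} follows from Young's inequality. For fixed $t$,
\[
\int_L^{2L}|z[g](t,r)|^m\,\frac{dr}r\le C\omega_L(g(t+\cdot))^m .
\]
Since $m\geq2$, \eqref{sum} gives $\int_0^\infty|z[g]|^m\,dr/r\le C\n g^m_{\dot H^s}$, which implies \eqref{short}.
\end{proof}

\section{Estimates for solutions with small radiation}

In the next statement $g_0$ plays the role of the incoming wave, and $g_{t_*}$ that of the outgoing wave. Nothing is assumed about the size of $\vec u$ in $\HH$.

\begin{thm}[Rigidity]\label{trig}
For every $\delta>0$ there is $\eps=\eps(\delta,p)>0$ with the following property. Let $u$ be a solution of \eqref{w} on $[0,T]$, let $5\le t_*\le T<\infty$, and assume that
\begin{equation}\label{hyp}
\n z_{\{\eta<-1\}}\le\eps,\qquad[g_0]_{(2,4)}\le\eps,\qquad\omega_1(g_{t_*})\le\eps .
\end{equation}
Then $\n z_{\Omega_y}\le\delta$ for some $y\in(\frac52,\frac72)$.
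\end{thm}

The proof starts from the identities, valid for $0<t<T$ and $\eta<t_*$,
\begin{align}
\partial_\xi w&=g_0'(\xi)+\frac12\int_0^tN(t',\xi-t')\,dt',\label{in}\\
\partial_\eta w&=-g_{t_*}'(\eta)-\frac12\int_t^{t_*}N(t',t'-\eta)\,dt'.\label{out}
\end{align}
Here $N$ is written as a function of $(t,r)$. For smooth data and sources they follow by integrating $4\partial_\xi\partial_\eta w=N$. By density and Lemma \ref{lstr}, they hold in the sense of distributions in general.

We first stay away from the axis. Let
\[
\Sigma_\lambda=\{-2<\eta<4,\ \xi>2,\ r>\lambda\}.
\]

\begin{lem}\label{lstrip}
Let $0<\lambda\le1$. If \eqref{hyp} holds with $\eps$ small in terms of $\lambda$, then $\n z_{\Sigma_\lambda}\le C_\lambda\eps$. In particular,
\begin{equation}\label{away}
\n z_{\Omega_y\cap\{r>\lambda\}}\le C_\lambda\eps\qquad\text{for all }y\in(2,4).
\end{equation}
\end{lem}

\begin{proof}
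Write $w$ as a function of $(\xi,\eta)$, extended by zero for $t>T$, and put
\[
A(\xi)=\int_{-2}^{-1}|w(\xi,\eta_1)|\,d\eta_1,\qquad
B(\eta)=\int_{-2}^{-1}|g_{t_*}(\eta)-g_{t_*}(\eta_1)|\,d\eta_1 .
\]
Let $\xi>2$ and $-1<\eta<4$. Integrate \eqref{out} from $\eta_1$ to $\eta$, and average over $\eta_1\in(-2,-1)$. We obtain, almost everywhere,
\begin{equation}\label{point}
|w(\xi,\eta)|\le A(\xi)+B(\eta)+\iint_{R(\xi,\eta)}(r')^\alpha|z|^p\,d\mu .
\end{equation}
Here $R(\xi,\eta)$ is the union, over $-2<\eta'<\eta$, of the segments on which $\eta'$ is constant and which join $(\xi,\eta')$ to the line $t=t_*$. If $t\le t_*$, its points satisfy
\begin{equation}\label{geom}
\xi'\geq\xi,\qquad\eta'<\eta,\qquad r'>r,\qquad t'\le t_* .
\end{equation}
If $t>t_*$, they satisfy $\xi'>2$, $r'>1$ and $t'\le t$, because $t_*\geq5$.

Consider the following increasing family of sets $D$. First take $\Sigma_\rho\cap\{t<t_*\}$, with $\rho$ decreasing from $t_*+2$ (where the set is empty) to $\lambda$. Then take $\Sigma_\lambda\cap\{t<\tau\}$, with $\tau$ increasing from $t_*$ to $T$. Each $D$ contains $R(\xi,\eta)$, up to a null set, whenever it contains $(\xi,\eta)$. Moreover,
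\begin{equation}\label{source}
\iint_Dr^\alpha|z|^p\,d\mu\le C_\lambda\n z_D^p .
\end{equation}
For $p<3$ this holds because $\alpha<0$. For $p\geq3$ it follows from the Cauchy--Schwarz inequality, since $\iint_{\Sigma_\lambda}r^{2\alpha}d\mu\le6\int_\lambda^\infty r^{2\alpha-2}dr<\infty$.

Since $\sigma>0$, for any function $f$ of $\eta$ we have
\[
\n{r^{-\alpha}f(\eta)}_{\Sigma_\lambda}\le C_\lambda\n f_{L^m(-2,4)}.
\]
We apply this to $f=1$ and to $f=B$, noting that $\n B_{L^m(-2,4)}\le C\omega_1(g_{t_*})$. Finally, the radius of the point $(\xi,\eta_1)$ is at most $r+3\le C_\lambda r$, so that
\[
\n{r^{-\alpha}A(\xi)}_{\Sigma_\lambda}\le C_\lambda\n z_{\{\eta<-1\}} .
\]
Using \eqref{point} where $\eta>-1$ and \eqref{hyp} where $\eta<-1$, we get
\[
\n z_D\le C_\lambda\eps+C_\lambda\n z_D^p,
\]
with constants independent of $t_*$ and $T$. The continuity argument concludes the proof.
\end{proof}

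\section{Application, growth of the critical norm}

We now state our main result and deduce it from Theorem \ref{trig}.

\begin{thm}\label{tmain}
Let $1+\sqrt2<p<5$. There is $c_p>0$ such that every solution of \eqref{w} with radial data in $\HH$ satisfies exactly one of the following:
\begin{itemize}
\item[i)] $T_+=+\infty$ and $u$ scatters;
\item[ii)] $T_+=+\infty$ and $\liminf_{t\to+\infty}(\log t)^{-1/2}\n{\vec u(t)}_\HH\geq c_p$;
\item[iii)] $T_+<+\infty$ and $\n{\vec u(t)}_\HH\to+\infty$ as $t\uparrow T_+$.
\end{itemize}
\end{thm}

\begin{cor}
Let $1+\sqrt2<p<5$. A radial solution which is bounded in $\HH$ on $[0,T_+)$ is global and scatters. A global radial solution scatters as soon as $\n{\vec u(t_n)}_\HH=o((\log t_n)^{1/2})$ along one sequence $t_n\to+\infty$.
\end{cor}

In the proof we fix $\eps=\min(\eps(\delta_0,p),\delta_0)$, where $\delta_0$ is as in Lemma \ref{lcaus} and $\eps(\delta_0,p)$ as in Theorem \ref{trig}.

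\begin{proof}[Proof of Theorem \ref{tmain} when $T_+=+\infty$]
Assume that $u$ does not scatter. By \eqref{free}, dominated convergence and Lemma \ref{lcaus} i), there is $L_0>0$ such that, on $[0,+\infty)$,
\[
\n z_{\{\eta<-L_0\}}\le\eps,\qquad[g_0]_{(L_0,+\infty)}\le\eps .
\]
We claim that
\begin{equation}\label{every}
\omega_L(g_\tau)>\eps\qquad\text{whenever }L_0\le L\le\tau/5 .
\end{equation}
Suppose that this fails for some $L$ and $\tau$, and let $T\geq\tau$. After scaling by $L$, Theorem \ref{trig} applies on $[0,T]$ and gives $y\in(2L,4L)$ with $\n z_{\Omega_y}\le\delta_0$. By Lemma \ref{lcaus} ii), $\n z_{\{\eta>y\}}\le1$. These two regions cover $\{4L<t<T\}$, up to a null set. So $\n z_{\{4L<t<T\}}\le1+\delta_0$ for every $T$, and $u$ scatters by \eqref{crit}. This proves \eqref{every}.

Summing \eqref{every} over dyadic $L$ and using \eqref{sum}, we find
\[
\eps^2\Big(\log_2\frac{\tau}{5L_0}-1\Big)\le C\n{g_\tau}^2_{\dot H^s}\le C\n{\vec u(\tau)}^2_\HH .
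\]
Since $\eps$ and $C$ depend only on $p$, this is ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain} when $T_+<+\infty$]
Suppose that iii) fails. After reversing, translating and scaling time, we have a solution on $(0,1]$ and times $t_n\downarrow0$ with $\n{g_{t_n}}_{\dot H^s}\le M$, while $\n z_{\{0<t<1\}}=\infty$ by \eqref{crit}. We may assume that $g_{t_n}\rightharpoonup g$ weakly in $\dot H^s$.

\emph{Step 1. For each $\rho>0$, $\n z_{\{\eta<-\rho\}}<\infty$.} In this region $r>\rho$. By \eqref{short}, Lemma \ref{lcaus} i) applies on $[t_n,\tau]$, for some $\tau=\tau(\rho,M)>0$, and gives a bound independent of $n$. On $[\tau,1]$ the norm is finite by definition.

\emph{Step 2. For each $\rho>0$, $[g_{t_n}-g]_{\{|x|>\rho\}}\to0$.} Let $t_k<t_n<\rho/4$. A source point with $t<t_n$ and $\eta\geq-\rho/2$ has $(\eta,\xi)\subset(-\rho,\rho)$, so it does not change the profile on $\{|x|>\rho\}$. By Lemma \ref{lstr} and \eqref{free},
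\[
[g_{t_n}-g_{t_k}]_{\{|x|>\rho\}}\le C\n z^p_{\{\eta<-\rho/2,\ t<t_n\}} .
\]
Let $k\to\infty$, using weak lower semicontinuity, and then $n\to\infty$, using Step 1.

\emph{Step 3. The exterior of the cone.} Fix $\tau\in(0,1]$ with $\n{z[g]}_{\{0<t<\tau\}}\le\eps/4$. In $\{\eta<-\rho\}$ we also have $\xi>\rho$. So by Step 2, \eqref{free} and Lemma \ref{lcaus} i), $\n z_{\{\eta<-\rho,\ t_n<t<\tau\}}\le\eps$ for large $n$. Letting $n\to\infty$ and then $\rho\to0$,
\begin{equation}\label{ext}
\n z_{\{\eta<0,\ 0<t<\tau\}}\le\eps .
\end{equation}

\emph{Step 4. Conclusion.} By \eqref{sum} and dominated convergence, there is a dyadic $L\le\tau/6$ such that
\[
\omega_L(g_\tau)<\eps,\qquad[g]_{(L,5L)}<\eps,\qquad[g_\tau]_{(-L,5L)}\le\delta_0 .
\]
For large $n$ we have $t_n<L$ and, by Step 2, $[g_{t_n}]_{(L,5L)}\le\eps$. Also $\omega_L(g_\tau(t_n+\cdot))\le\eps$, by continuity of translations in $\dot H^s$. With \eqref{ext}, these are the hypotheses of Theorem \ref{trig} for $u(t_n+\cdot)$, scaled by $L$, with $t_*=T=(\tau-t_n)/L$. We obtain $y_n\in(2L,5L)$ such that $\n z_{\Omega_{y_n}}\le\delta_0$ on $[t_n,\tau]$. By Lemma \ref{lcaus} iii), $\n z_{\{-L<\eta<\xi<y_n\}}\le1$ on the same interval. These two regions and the one in \eqref{ext} cover $\{t_n<t<2L\}$, up to a null set. Letting $n\to\infty$ gives $\n z_{\{0<t<2L\}}<\infty$, a contradiction.
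\end{proof}

\section{Rigidity Theorem, Part 1}

By \eqref{away}, to prove Theorem \ref{trig} it remains to estimate $z$ in
\[
\Gamma_y=\Omega_y\cap\{r<1/4\},
\]
for a suitable $y\in(\frac52,\frac72)$. In $\Gamma_y$ we have $\xi,\eta\in(2,4)$, and hence $t<t_*$. In this section we do this for $p<3$, and then classify the limiting solutions which will appear for $p\geq3$.

\begin{pp}\label{psub}
Theorem \ref{trig} holds for $1+\sqrt2<p<3$.
\end{pp}

\begin{proof}
Here $m=p$, $\alpha<0$ and $0<p\sigma<1$. The functions $A$, $B$ in \eqref{point} have norm at most $C\eps$ in $L^p(2,4)$. By Fubini's theorem we can choose $y\in(\frac52,\frac72)$ with
\[
\int_2^4|x-y|^{-p\sigma}\big(A(x)^p+B(x)^p\big)\,dx\le C\eps^p .
\]
Integrating $r^{-1-p\sigma}$ in the other null variable, we get
\[
\n{r^{-\alpha}(A(\xi)+B(\eta))}_{\Gamma_y}\le C\eps .
\]
For $(\xi,\eta)\in\Gamma_y$, \eqref{geom} shows that $R(\xi,\eta)\subset\Omega_y\cap\{r'>r\}$. The part where $r'>1/4$ contributes at most $C\eps^p$ to the integral in \eqref{point}, by \eqref{source} and Lemma \ref{lstrip}. Since $\alpha<0$,
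\[
\n{r^{-\alpha}1_{\{r<r'\}}}_{\Omega_y}^p\le2\int_0^{r'}r^{-p\alpha}\,\frac{dr}r=C(r')^{-p\alpha}.
\]
Put $X(\lambda)=\n z_{\Gamma_y\cap\{r>\lambda\}}$. Minkowski's inequality in \eqref{point} now gives
\[
X(\lambda)\le C\eps+C\iint_{\Gamma_y\cap\{r'>\lambda\}}|z|^p\,d\mu=C\eps+CX(\lambda)^p,
\]
with $C$ independent of $\lambda$. Since $X(1/4)=0$, the continuity argument yields $\n z_{\Gamma_y}\le C\eps$.
\end{proof}

\begin{rem}
So far we have not used the sign of $F$. Thus, for $1+\sqrt2<p<3$, Theorem \ref{tmain} also holds for the non-linearities $-|u|^{p-1}u$ and $|u|^p$.
\end{rem}

In the rest of the paper $3\le p<5$, so that $m=2p$ and $0\le\alpha<\frac12$. Set
\[
\gamma=\tfrac12-\alpha>0,\qquad\kappa=(\alpha(1-\alpha))^{\frac1{p-1}},\qquad
Q_\rho=\Omega_0\cap\{\rho/2<r<\rho\}.
\]
The trapezoids $Q_\rho$ are dilates of each other, and $\mu(Q_\rho)=2\log2$. When the free waves are removed from \eqref{in} and \eqref{out}, these identities take the form
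\begin{equation}\label{nr}
\begin{aligned}
\partial_\xi V(t,r)&=\frac12\int_r^\infty N(t+r-r',r')\,dr',\\
\partial_\eta V(t,r)&=-\frac12\int_r^\infty N(t-r+r',r')\,dr' .
\end{aligned}
\end{equation}
For $(t,r)\in\Omega_0$, both rays lie in $\Omega_0$. If $N=r^{\alpha-2}h$ and $G$ denotes either integral in \eqref{nr}, then for $k=2,4$
\begin{equation}\label{grad}
\n{r^{1-\alpha}G}_{L^k(Q_\rho,d\mu)}\le C\sum_{j\geq0}2^{-j\gamma}\n h_{L^k(Q_{2^j\rho},d\mu)} .
\end{equation}
To see this, scale to $\rho=1$. By H\"older's inequality in $r'$, the part $2^{j-1}<r'<2^j$ of the integral has norm at most
\[
C\,2^{j(\alpha-2)}\,2^{j(1-1/k)}\,2^{2j/k}\n h_{L^k(Q_{2^j},d\mu)},
\]
and $\alpha-1+1/k\le-\gamma$.

\begin{dfn}
A function $V$ on $\Omega_0\cap\{r>1/2\}$ is \emph{non-radiative, with bound $M$}, if $\n{r^{-\alpha}V}_{Q_\rho}\le M$ for all $\rho\geq1$, and \eqref{nr} holds in the sense of distributions with $N=r^{\alpha-2}F(r^{-\alpha}V)$.
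\end{dfn}

\begin{lem}\label{lreg}
Such a $V$ is a $C^3$ solution of \eqref{1d}, and
\[
|\nabla^jV|\le C(M)\,r^{\alpha-j},\qquad j=0,1,2,
\]
where $C(M)\to0$ as $M\to0$.
\end{lem}

\begin{proof}
By scaling, we may estimate on $Q_1$. By \eqref{grad} with $k=2$, $V$ is bounded in $H^1(Q_1)$, and so in $L^{4p}(Q_1)$. This holds at every scale, so \eqref{grad} with $k=4$ bounds $V$ in $W^{1,4}(Q_1)\subset C(\overline{Q_1})$. Thus $N$ is continuous and $|N|\le C(M)r^{\alpha-2}$. By \eqref{nr}, $V\in C^1$, with the stated bound. Since $F\in C^2$, we can then differentiate \eqref{nr} twice under the integral sign, gaining a factor $r^{-1}$ each time.
\end{proof}

A function $V=r^\alpha\zeta(-\log r)$ is a stationary solution of \eqref{1d} if and only if $\zeta$ solves the Emden--Fowler equation
\begin{equation}\label{ode}
\zeta''+(1-2\alpha)\zeta'+U'(\zeta)=0,\qquad U(\zeta)=\frac{|\zeta|^{p+1}}{p+1}-\alpha(1-\alpha)\frac{\zeta^2}2 .
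\end{equation}
Since $p<5$, the friction $1-2\alpha$ is positive, and the energy $\frac12(\zeta')^2+U(\zeta)$ is strictly decreasing on non-constant solutions. So solutions extend to $+\infty$ and stay bounded there. By LaSalle's principle, if $(\zeta,\zeta')$ is bounded near $+\infty$ or near $-\infty$, it converges there to one of the equilibria $(0,0)$, $(\pm\kappa,0)$. The points $\pm\kappa$ are the global minima of $U$.

\begin{pp}\label{pliou}
There is $c_0>0$ such that the following holds for non-radiative $V$.
\begin{itemize}
\item[(a)] If $|r^{-\alpha}V|\le c_0$ and $V\not\equiv0$, then $p>3$ and $V=r^\alpha Z(r)$. Here $Z$ is bounded on $(0,\infty)$, $r^\alpha Z$ is a stationary solution on $(0,\infty)$, and $Z(r)\to\kappa$ or $Z(r)\to-\kappa$ as $r\to0$.
\item[(b)] If $p>3$ and $|r^{-\alpha}V-\kappa|\le c_0$, then $V=\kappa r^\alpha$.
\item[(c)] Two non-radiative functions which agree for large $r$ are equal.
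\end{itemize}
\end{pp}

\begin{proof}
Let $\psi=\partial_tV$ and $P=p\,r^{-2}|r^{-\alpha}V|^{p-1}$, so that $\partial_tN=P\psi$.

(a) By Lemma \ref{lreg}, $K=\sup r^{1-\alpha}|\psi|$ is finite. Add the two identities \eqref{nr} and use the mean value theorem in $t$. This gives
\[
|\psi(t,r)|\le p\,c_0^{p-1}K\int_r^\infty(r'-r)(r')^{\alpha-3}\,dr'\le2p\,c_0^{p-1}Kr^{\alpha-1}.
\]
For small $c_0$ we get $K=0$. Thus $V=r^\alpha\zeta(-\log r)$, where $\zeta$ solves \eqref{ode} and $(\zeta,\zeta')$ is bounded near $-\infty$. Taking $c_0<\kappa$ if $p>3$, the limit at $-\infty$ is $(0,0)$. Since $\zeta\not\equiv0$, its energy is negative. This is impossible for $p=3$, where $U\geq0$. For $p>3$ it forces the extension of $\zeta$ to tend to $\pm\kappa$ at $+\infty$. Take $Z(r)=\zeta(-\log r)$.

(b) We have $\partial_r^2\psi=\partial_t^2\psi-P\psi$, and $|r^2P-\Lambda|\le Cc_0$ with $\Lambda=p\kappa^{p-1}>0$. We regard $r$ as the time variable and set
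\[
E(r)=\int_{-r}^r\Big((\partial_r\psi)^2+(\partial_t\psi)^2+\frac\Lambda{r^2}\psi^2\Big)\,dt .
\]
The boundary terms in $E'(r)$ are $(\partial_r\psi\pm\partial_t\psi)^2+\Lambda r^{-2}\psi^2$ at $t=\pm r$, which are non-negative. Hence
\[
E'(r)\geq2\int_{-r}^r\Big(\frac\Lambda{r^2}-P\Big)\psi\,\partial_r\psi\,dt-\frac{2\Lambda}{r^3}\int_{-r}^r\psi^2\,dt\geq-\frac{2+Cc_0}rE(r).
\]
So $r^{2+Cc_0}E(r)$ is non-decreasing. On the other hand, $E(r)=O(r^{2\alpha-3})$ by Lemma \ref{lreg}. If $Cc_0<1-2\alpha$, it follows that $E\equiv0$, and $V$ is stationary. The corresponding $\zeta$ tends to $\kappa$ at $-\infty$. Its energy is already minimal there, so $\zeta\equiv\kappa$.

(c) Suppose that $V_1=V_2$ for $r\geq r_0$, and let $d(r)=\sup_{|t|<r}|V_1-V_2|$. By \eqref{nr} and Lemma \ref{lreg}, $|\partial_r(V_1-V_2)(t,r)|\le C'\int_r^{r_0}d$, where $C'$ depends on the bounds of $V_1$ and $V_2$. Integrating in $r$ at fixed $t$ gives $d(r)\le C'r_0\int_r^{r_0}d$. By Gronwall's lemma, $d\equiv0$.
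\end{proof}

\section{Rigidity Theorem, Part 2}

We now prove Theorem \ref{trig} for $3\le p<5$. Let $u_n$ be solutions on $[0,T_n]$ which satisfy \eqref{hyp}, with times $t_{*,n}$ and with $\eps_n\to0$. It suffices to find $y_n\in(\frac52,\frac72)$ such that $\n{z_n}_{\Gamma_{y_n}}\to0$.

Let $f_n^-$ and $f_n^+$ be the profiles of $u_n$ at the times $0$ and $t_{*,n}$. We choose $y_n$ so that
\begin{equation}\label{good}
\int_2^4\frac{|f_n^\pm(x)-f_n^\pm(y_n)|^m}{|x-y_n|^{1+m\sigma}}\,dx\le4\eps_n^m,\qquad
\iint_{\Omega_{y_n}}\frac{|z_n|^m}r\,d\mu<\infty .
\end{equation}
The first condition holds on a set of positive measure, by \eqref{hyp}. The second holds for almost every vertex, since $\int1_{\Omega_y}(t,r)\,dy=2r$. In $\Gamma_{y_n}$ write $w_n=\phi_n+v_n$, where
\[
\phi_n=\big(f_n^-(\xi)-f_n^-(y_n)\big)-\big(f_n^+(\eta)-f_n^+(y_n)\big).
\]
Replace $z_n$ by zero outside $0<t<t_{*,n}$, which does not change it in $\Gamma_{y_n}$. Then translate time so that $y_n$ becomes $0$. By \eqref{in} and \eqref{out}, $v_n$ satisfies \eqref{nr} in $\Gamma_0$, with $N=r^{\alpha-2}F(z_n)$. By \eqref{good},
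\begin{equation}\label{phi}
\n{r^{-\alpha}\phi_n}_{Q_\rho}\le C\eps_n\rho^{\sigma-\alpha}=C\eps_n\rho^{1/m},\qquad\rho\le1/4 .
\end{equation}
The function $x_n(\rho)=\n{z_n}_{Q_\rho}$ is continuous. By \eqref{away} and \eqref{good},
\begin{align}
&\sup_{\rho\geq\lambda}x_n(\rho)\to0\quad\text{as $n\to\infty$, for each }\lambda>0,\label{big}\\
&x_n(\rho)=O(\rho^{1/m})\quad\text{as $\rho\to0$, for each }n.\label{small}
\end{align}

\begin{lem}\label{lcomp}
Assume that $\rho_n\to0$ and that $x_n(\rho)\le M$ for all $\rho\geq\rho_n$. Then there is a non-radiative $V$, with bound $M$, such that along a subsequence $z_n(\rho_n\,\cdot)\to r^{-\alpha}V$ in $L^m(Q_\rho)$ for every $\rho\geq1$.
\end{lem}

\begin{proof}
By \eqref{phi} and \eqref{grad}, the functions $\rho_n^{-\alpha}v_n(\rho_n\,\cdot)$ are bounded, for large $n$, in $H^1(\Omega_0\cap\{\frac12<r<\rho\})$, for each $\rho$. By Rellich's theorem in the plane, a subsequence converges in $L^m$ on these sets to some $V$. By \eqref{phi}, $z_n(\rho_n\,\cdot)\to r^{-\alpha}V$ there. Hence $F(z_n(\rho_n\,\cdot))-F(r^{-\alpha}V)$ tends to zero in each $L^2(Q_{2^j},d\mu)$, $j\geq0$, and its norm there is at most $2M^p$. Applying \eqref{grad} to this difference, we can pass to the limit in \eqref{nr}.
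\end{proof}

\begin{lem}\label{lsup}
$X_n=\sup_{\rho>0}x_n(\rho)$ tends to zero.
\end{lem}

\begin{proof}
If not, then along a subsequence $X_n>\delta_1$, where $\delta_1\in(0,1)$ may be taken as small as we like. Let $\rho_n$ be the largest number with $x_n(\rho_n)=\delta_1$. By \eqref{big}, it exists for large $n$, and $\rho_n\to0$. Lemma \ref{lcomp} gives a non-radiative $V$ with bound $\delta_1$ and with $\n{r^{-\alpha}V}_{Q_1}=\delta_1$. For small $\delta_1$, Lemma \ref{lreg} shows that Proposition \ref{pliou}(a) applies. If $p=3$, this is already a contradiction.

Let $p>3$. Then $V=r^\alpha Z(r)$. Replacing $u_n$ by $-u_n$ if needed, $Z$ extends continuously to $r=0$ with $Z(0)=\kappa$. We now compare $z_n$ with this stationary solution at smaller scales. Put
\[
d_n(\rho)=\n{z_n-Z(r/\rho_n)}_{Q_\rho},\qquad0<\rho\le\rho_n .
\]
Then $d_n(\rho_n)\to0$. On the other hand, for fixed $n$, \eqref{small} gives $d_n(\rho)\to\kappa\,\mu(Q_1)^{1/m}>\kappa$ as $\rho\to0$. Let $0<\delta_2<\min(\kappa,1)$. For large $n$ there is a largest $\rho_n'<\rho_n$ with $d_n(\rho_n')=\delta_2$. For all $\rho\geq\rho_n'$ we have
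\[
x_n(\rho)\le M:=1+2\sup|Z|,
\]
and $M$ does not depend on $\delta_2$. Apply Lemma \ref{lcomp} at the scales $\rho'_n$, and call the limit $\widetilde V$. We may assume that $\rho_n'/\rho_n\to\ell\in[0,1]$. Then
\begin{equation}\label{exit}
\big\Vert r^{-\alpha}\widetilde V-Z(\ell r)\big\Vert_{Q_1}=\delta_2 .
\end{equation}

Suppose that $\ell>0$. Comparing the two limits, $\widetilde V=r^\alpha Z(\ell r)$ for $r>1/(2\ell)$. The function $r^\alpha Z(\ell r)$ is itself non-radiative, since $Z$ is bounded and this function is a stationary solution whose derivative vanishes at infinity. By Proposition \ref{pliou}(c), the two functions agree for $r>1/2$. This contradicts \eqref{exit}.

Suppose that $\ell=0$. By the choice of $\rho_n'$, we have $\Vert r^{-\alpha}\widetilde V-\kappa\Vert_{Q_\rho}\le\delta_2$ for all $\rho\geq1$. By Lemma \ref{lreg}, $r|\nabla(r^{-\alpha}\widetilde V)|$ is bounded in terms of $M$ alone. So if $\delta_2$ was chosen small enough in terms of $M$, then $|r^{-\alpha}\widetilde V-\kappa|\le c_0$ everywhere. By Proposition \ref{pliou}(b), $\widetilde V=\kappa r^\alpha$. This again contradicts \eqref{exit}.
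\end{proof}

It remains to sum over the scales. From now on $\rho$ is dyadic. Let $\bar v_n(\rho)$ be the mean of $v_n$ on $Q_\rho$, and let
\[
S_n(\rho)=\sum_{j\geq0}2^{-j\gamma}x_n(2^j\rho)^p .
\]
For $\rho\le1/4$, estimate \eqref{grad} with $k=2$ and the Sobolev--Poincar\'e inequality on $\Omega_0\cap\{\rho/4<r<\rho\}$ give
\[
\n{r^{-\alpha}(v_n-\bar v_n(\rho))}_{Q_\rho}+\rho^{-\alpha}|\bar v_n(\rho)-\bar v_n(\rho/2)|\le CS_n(\rho/2).
\]
Since $\alpha\geq0$, \eqref{phi} and \eqref{small} show that $\bar v_n(\rho)\to0$ as $\rho\to0$. We can therefore write $\bar v_n(\rho)$ as a telescoping sum, and we obtain
\begin{equation}\label{tele}
x_n(\rho)\le C\eps_n\rho^{1/m}+C\sum_{i\geq1}S_n(2^{-i}\rho),\qquad\rho\le1/4 .
\end{equation}
Let $\nu=\frac12\min(\gamma,1/m)$ and $Y_n=\sup_{\rho\le1/4}\rho^{-\nu}x_n(\rho)$, which is finite by \eqref{small}. For every dyadic $\rho$ we have
\[
x_n(\rho)^p\le CX_n^{p-1}(Y_n+X_n)\rho^\nu .
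\]
Since $\nu<\gamma$, the same bound holds for $S_n(\rho)$. Then \eqref{tele} gives
\[
Y_n\le C\eps_n+CX_n^{p-1}(Y_n+X_n).
\]
By Lemma \ref{lsup}, $Y_n\to0$. Hence $\n{z_n}_{\Gamma_0}^m=\sum_{\rho\le1/4}x_n(\rho)^m\le CY_n^m\to0$. This completes the proof of Theorem \ref{trig}, and with it that of Theorem \ref{tmain}.

\end{document}
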